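\documentclass[11pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{question}[thm]{Question}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\fsp}{\mathfrak{sp}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cS}{\mathcal{S}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Or}{O}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\Mp}{Mp}
\DeclareMathOperator{\Spin}{Spin}
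\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\re}{Re}

\title[Siegel Lifts of Harmonic Forms]{Siegel Lifts of Harmonic Forms and Applications to Geodesic Cycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $Y$ be a closed congruence hyperbolic $n$-manifold of simplest type. Bergeron, Millson and Moeglin~\cite{BMM} proved that totally geodesic submanifolds span the rational homology of $Y$ in codimension less than $n/3$. We prove that they also span $H_k(Y,\Q)$ whenever $k<n/2$ and $k\le (n+2)/3$. To do so we show that every non-zero harmonic $k$-form has a non-zero theta lift to a holomorphic Hilbert-Siegel cusp form of genus $n-k$. We also construct a $4$-manifold of this kind whose second homology is not spanned by totally geodesic surfaces. Hence, among the dimensions $n\ge 4$, such surfaces always span $H_2(Y,\Q)$ precisely when $n\ge 5$.
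\end{abstract}

\maketitle

\section{\bf Introduction}
The question below is a real hyperbolic counterpart of the Hodge conjecture. (Its terms are explained in Section~\ref{sec:manifolds}.)

\begin{question}\label{q:main}
Let $Y$ be a closed congruence hyperbolic $n$-manifold of simplest type. For which $k$ is $H_k(Y,\Q)$ spanned by the classes of closed immersed totally geodesic submanifolds?
\end{question}

Millson~\cite{Mil} and Millson-Raghunathan~\cite{MR} showed that such classes are non-zero in suitable covers, and Kudla and Millson~\cite{KM86,KM90} identified them with Fourier coefficients of Siegel modular forms. The main result on Question~\ref{q:main} is due to Bergeron, Millson and Moeglin~\cite{BMM}: the geodesic classes span when the codimension $n-k$ is less than $n/3$.

On a projective variety, the hard Lefschetz theorem would carry such a result from cycles of small codimension to cycles of small dimension. A real hyperbolic manifold has no Lefschetz class, so small $k$ is a separate problem. The case $k=1$ is elementary, because every non-trivial free homotopy class contains a closed geodesic. As far as we know, no case with $2\le k\le n/2$ has been decided. The nearest result is the Lefschetz property of Bergeron and Clozel~\cite{BC}, which detects a cohomology class of degree $k$ on geodesic submanifolds of dimension about $2k$. Question~\ref{q:main} asks for submanifolds of dimension $k$.

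We prove two results. The first (Theorem~\ref{thm:span}) is that totally geodesic submanifolds span $H_k(Y,\Q)$ whenever
\begin{equation}\label{eq:range}
1\le k<\frac n2\qquad\text{and}\qquad 3k\le n+2.
\end{equation}
This contains the whole range that is Poincar\'e dual to the one in~\cite{BMM}. For $n\le 8$ and for $n=10$, it is every positive degree below the middle. The proof consists in showing that the Kudla-Millson lift, from harmonic $k$-forms to holomorphic forms of genus $n-k$, is injective (Theorem~\ref{thm:main}).

The second result (Theorem~\ref{thm:four}) is a negative answer for $(n,k)=(4,2)$, caused by a root number. Together, the two results decide in every dimension $n\ge 4$ whether geodesic surfaces always span the second homology: they do if and only if $n\ge 5$. We do not settle the range $(n+2)/3<k<n/2$, whose first case is $(n,k)=(9,4)$.

The lift of a given automorphic representation may well vanish. However, periods are taken on one connected component at a time, so we are free to twist by characters of the orthogonal group. We show that some twist satisfies the non-vanishing criterion of Gan, Qiu and Takeda~\cite{GQT}. The use of quadratic twists and local signs for this purpose goes back to Waldspurger~\cite{Wal} for three variables, and to Harris, Soudry and Taylor~\cite{HST} for signature $(3,1)$; see also~\cite{Rob,Tak}. Bruinier and Funke~\cite{BF} used the Rallis inner product formula to prove injectivity of the Kudla-Millson lift in the opposite direction. As in~\cite{BMM}, we control $L$-functions through Arthur's classification~\cite{Art}, so our first result shares its dependence on the stabilisation of the twisted trace formula. The second does not.

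Sections~\ref{sec:manifolds} and~\ref{sec:theta} collect what we need about arithmetic hyperbolic manifolds and the theta correspondence. Section~\ref{sec:lifting} proves the injectivity of the lift. Section~\ref{sec:cycles} deduces the spanning theorem and constructs the $4$-manifold.

\section{\bf Background on arithmetic hyperbolic manifolds}\label{sec:manifolds}

\subsection{Manifolds and special cycles}
Let $F$ be a totally real field, with ad\`eles $\A$ and finite ad\`eles $\A_f$. Fix a real place $v_0$, and call the other real places \emph{definite}. Let $V$ be an anisotropic quadratic space over $F$ of dimension $m=n+1\ge 4$, which has signature $(n,1)$ at $v_0$ and is positive definite at the definite places. By Meyer's theorem, $F\ne\Q$ if $n\ge 4$.

Put $G=\Or(V)$, and let $G^0$ be the identity component of $G(F_{v_0})$. Choose an orthogonal decomposition $V_{v_0}=V_+\oplus V_-$ with $V_-$ a negative line, and set
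$$K=\Or(V_+)\times \Or(V_-),\qquad K^0=\SO(V_+).$$
Let $\fg=\mathfrak{k}\oplus\fp$ be the complexified Cartan decomposition. The space $D=G^0/K^0$ of negative lines in $V_{v_0}$ is hyperbolic $n$-space.

For a compact open subgroup $U\subset G(\A_f)$, put $\Gamma_U=G(F)\cap G^0\cap U$. A \emph{closed congruence hyperbolic manifold of simplest type} is a quotient $Y=\Gamma\backslash D$, where $\Gamma\subset G(F)\cap G^0$ is torsion-free and contains some $\Gamma_U$ with finite index.

Let $W\subset V$ be an $F$-subspace of signature $(k,1)$ at $v_0$. Let $D_W\subset D$ be the set of negative lines in $W_{v_0}$, and let $\Gamma_W\subset\Gamma$ be the pointwise stabiliser of $W^\perp$. Then
$$Z_W=\Gamma_W\backslash D_W\longrightarrow Y$$
is a totally geodesic immersion of a closed orientable $k$-manifold. We call it a \emph{special cycle}.

Let $\nu$ be the spinor norm, normalised to take the value $(x,x)$ on the reflection in $x$. For a quadratic Hecke character $\chi$, and a finite set $T$ of places with $|T|$ even, we have the automorphic characters
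$$\chi\circ\nu\qquad\text{and}\qquad {\det}_T=\prod_{v\in T}{\det}_v$$
of $G(\A)$. The first is trivial at the definite places. At $v_0$, the characters $\det$ and $\sgn\circ\,\nu$ generate the four characters of $G(F_{v_0})/G^0=K/K^0$.

\subsection{Connections with automorphic representations}
Let $1\le k<n/2$. There is a unique irreducible unitary $(\fg,K^0)$-module $J_k$ with $H^k(\fg,K^0;J_k)\ne 0$. It has the infinitesimal character of the trivial representation, it contains $\Lambda^k\fp$ exactly once, and it does not contain $\Lambda^{k-1}\fp$ (see~\cite[VI.4]{BW}).

We have $G(F_{v_0})\simeq (G^0\rtimes\Z/2\Z)\times\{\pm1\}$, so by uniqueness $J_k$ extends to a $(\fg,K)$-module. There are four extensions, which are twists of each other, and they are the only irreducible $(\fg,K)$-modules containing $J_k$. They are distinguished by the action of $K$ on the copy of $\Lambda^k\fp$, which is one of
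$$\Lambda^kV_+\boxtimes 1,\quad \Lambda^kV_+\boxtimes\sgn,\quad \Lambda^{n-k}V_+\boxtimes 1,\quad \Lambda^{n-k}V_+\boxtimes\sgn.$$
We write $\sigma=\Lambda^{n-k}V_+\boxtimes 1$, and we let $J_k^+$ be the extension that contains $\sigma$.

Let $\cA$ be the space of automorphic forms on the compact quotient $G(F)\backslash G(\A)$ that are invariant under $G(F_v)$ for all definite $v$. Given $\eta\in\Hom_{K^0}(\Lambda^k\fp,\cA)$ and $a\in G(\A_f)$, the restriction of $\eta$ to $G^0\times\{a\}$ is a $k$-form $\eta_a$ on a congruence quotient of $D$. The $\eta_a$ determine $\eta$, because $G(F)$ meets every component of $G(F_{v_0})$. Let $\cH^k$ be the space of those $\eta$ for which all the $\eta_a$ are harmonic. Matsushima's formula reads
\begin{equation}\label{eq:matsushima}
\cH^k=\bigoplus_J \Hom_{K^0}(\Lambda^k\fp,J)\otimes\Hom_{(\fg,K)}(J,\cA),
\end{equation}
where $J$ runs over the four extensions of $J_k$. The first factors are lines, on which $K/K^0$ acts by four distinct characters. The second factors are semisimple $G(\A_f)$-modules.

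\subsection{Standard $L$-functions}
Put $N=2\lfloor m/2\rfloor$. For $b\ge1$, let
$$[b]=\Big\{\frac{b-1}2,\frac{b-3}2,\dots,\frac{1-b}2\Big\}.$$
The following weak transfer is all that we use from~\cite{Art}. For groups that are not quasi-split, see~\cite{BC,BMM,Shin}.

\begin{thm}[Arthur]\label{thm:arthur}
Let $\Pi\subset\cA$ be irreducible, with $\Pi_{v_0}$ an extension of $J_k$. There are self-dual unitary cuspidal representations $\tau_i$ of $\GL_{a_i}(\A)$ and integers $b_i\ge1$, with $\sum_i a_ib_i=N$, such that the isobaric sum of the $\tau_i|\cdot|^{j}$, $j\in[b_i]$, has the Satake parameter of $\Pi$ at almost every place. At every real place, its infinitesimal character is the multiset
$$\rho=\Big\{\pm\Big(\frac{n-1}{2}-l\Big):\ 0\le l<N/2\Big\}.$$
\end{thm}

Thus, for $\chi$ quadratic and $S$ a large enough finite set of places,
\begin{equation}\label{eq:factor}
L^S(s,\Pi\otimes\chi\circ\nu)=\prod_i\prod_{j\in[b_i]}L^S(s+j,\tau_i\otimes\chi).
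\end{equation}
By Jacquet and Shalika~\cite{JS76,JS81}, $L^S(s,\tau_i\otimes\chi)$ has no zero with $\re s\ge1$. It has no pole there either, except at $s=1$ when $\tau_i\otimes\chi$ is the trivial character.

\begin{rem}\label{rem:det}\rm
If $4\mid m$, then some $b_i$ is odd. Otherwise almost all Satake parameters of $\Pi$ would have determinant $1$. But their determinants are the values of the discriminant character of $V$, which is non-trivial at $v_0$.
\end{rem}

\section{\bf Background on the theta correspondence}\label{sec:theta}

\subsection{Local and global lifts}
Let $\Mp_{2j}$ be the metaplectic double cover of $\Sp_{2j}$. We use the Weil representation $\omega$ of $\Mp_{2j}(\A)\times G(\A)$ on $\cS(V(\A)^j)$ that is attached to the standard additive character and in which $G(\A)$ acts linearly.

An irreducible representation $\Pi_v$ of $G(F_v)$ \emph{occurs in genus $j$} if it is a quotient of $\cS(V_v^j)$. At a real place, this refers to its smooth globalisation. It then occurs in every higher genus, and we write $j(\Pi_v)$ for the least genus in which it occurs. We need three local facts.

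\begin{enumerate}
\item[(L1)] At every place, $j(\Pi_v)+j(\Pi_v\otimes\det)=m$ (Sun and Zhu~\cite{SZ}).
\item[(L2)] If $v\nmid 2$, and $V_v$ and $\Pi_v$ are unramified, then $j(\Pi_v)\le m/2$ (see~\cite{Ral} and~\cite[Chapitre~5]{MVW}).
\item[(L3)] Let $v$ be finite and $V_v$ split, of Witt index $r=\lfloor m/2\rfloor$. Let $\Pi_v$ be a subquotient of a principal series with characters $\mu_1,\dots,\mu_r$ of $F_v^\times$. If $j(\Pi_v)<r$, then some $\mu_i$ is unramified. This is a case of Kudla's theorem on supercuspidal supports~\cite{Kud}.
\end{enumerate}

For an irreducible automorphic representation $\Pi$ of $G(\A)$, the global lift $\Theta_j(\Pi)$ is spanned by the functions
\begin{equation}\label{eq:B}
B(\Phi,f)(h')=\int_{G(F)\backslash G(\A)}\ \sum_{x\in V^j}\big(\omega(h',h)\Phi\big)(x)\,f(h)\,dh
\end{equation}
on $\Mp_{2j}(\A)$, with $\Phi\in\cS(V(\A)^j)$ and $f\in\Pi$. Irreducible representations of orthogonal groups are self-dual. So if $\Theta_j(\Pi)\ne0$, then every $\Pi_v$ occurs in genus $j$. As $V$ is anisotropic, $\Pi$ is cuspidal and the next two theorems apply to it.

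\begin{thm}[Moeglin~\cite{Moe}, Ginzburg-Jiang-Soudry~\cite{GJS}]\label{thm:pole}
Let $j\ge0$ be an integer with $m/2-j>1$. If $L^S(s,\Pi)$ is holomorphic for $\re s>m/2-j$ and has a pole at $s=m/2-j$, then $\Theta_j(\Pi\otimes\det_T)\ne0$ for some $T$.
\end{thm}

\begin{thm}[{Gan-Qiu-Takeda~\cite[Section~11]{GQT}}]\label{thm:gqt}
Let $m\le 2g\le 2m-2$. Suppose that
\begin{enumerate}
\item[(i)] $\Theta_j(\Pi)=0$ for all $j<g$;
\item[(ii)] every $\Pi_v$ occurs in genus $g$;
\item[(iii)] the complete standard $L$-function $L(s,\Pi)$ does not vanish at $s=g-m/2+1$.
\end{enumerate}
Then $\Theta_g(\Pi)\ne0$.
\end{thm}

The local factors of $L(s,\Pi)$ are those of the doubling method~\cite{LR,Yam}. They have no zeros, so it suffices to check (iii) for $L^S(s,\Pi)$.

\subsection{The Fock model}
At $v_0$, the Fock model in genus $j$ is the polynomial ring
$$\cF_j=\C[x_{\alpha i},\,y_i:\ 1\le\alpha\le n,\ 1\le i\le j],$$
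viewed as a dense subspace of $\cS(V_{v_0}^j)$. The group $\Or(V_+)$ acts on the index $\alpha$, and $\Or(V_-)$ changes the sign of all the $y_i$. With non-zero constants $c$ and $c'$, whose values play no part, a basis of $\fp$ acts by
$$X_\alpha=\sum_i x_{\alpha i}y_i+c\sum_i\frac{\partial^2}{\partial x_{\alpha i}\partial y_i},$$
and $\fsp_{2j}(\C)$ contains the operators
\begin{equation}\label{eq:sp}
\sum_\alpha x_{\alpha i}x_{\alpha l}+c'\frac{\partial^2}{\partial y_i\partial y_l},\qquad
y_iy_l+c'\sum_\alpha\frac{\partial^2}{\partial x_{\alpha i}\partial x_{\alpha l}}.
\end{equation}
For a subset $I\subset\{1,\dots,n\}$ of size $j$, let $\Delta_I$ be the corresponding maximal minor of $(x_{\alpha i})$. The next lemma is a case of Howe's theory of harmonics~\cite{How}.

\begin{lem}\label{lem:fock}
Let $j\le n$.
\begin{enumerate}
\item[(i)] For $j<l\le n$, the $\Or(V_+)$-type $\Lambda^lV_+$ does not occur in $\cF_j$.
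\item[(ii)] The isotypic subspace of $\cF_j$ of type $\Lambda^jV_+\boxtimes1$ is generated under $\fsp_{2j}(\C)$ by the $\Delta_I$. The one of type $\Lambda^jV_+\boxtimes\sgn$ is generated by the $y_i\Delta_I$.
\item[(iii)] At a definite place, the $G(F_v)$-invariants in the Fock model are generated under $\fsp_{2j}(\C)$ by the Gaussian.
\end{enumerate}
\end{lem}

\begin{proof}
By~\cite{KV}, $\C[x_{\alpha i}]$ is spanned by products of harmonic polynomials with polynomials in the invariants $r_{il}=\sum_\alpha x_{\alpha i}x_{\alpha l}$. The types that occur have at most $j$ rows, and the harmonic polynomials of type $\Lambda^jV_+$ are spanned by the $\Delta_I$. This gives (i). It also shows that the two spaces in (ii) are generated by the stated elements over the ring $\C[r_{il},y_iy_l]$. By~\eqref{eq:sp}, multiplication by $r_{il}$ or by $y_iy_l$ differs from an element of $\fsp_{2j}(\C)$ by a $K$-equivariant operator that lowers the degree. So (ii) follows by induction on the degree. At a definite place the invariants are the polynomials in the $r_{il}$, and multiplication by $r_{il}$ belongs to $\fsp_{2j}(\C)$. This gives (iii).
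\end{proof}

\begin{lem}\label{lem:arch}
Let $1\le k<n/2$. Every extension $J$ of $J_k$ has $j(J)\ge k$, and $j(J_k^+)=n-k$.
\end{lem}

\begin{proof}
Lemma~\ref{lem:fock}(i) gives $j(J)\ge k$ and $j(J_k^+)\ge n-k$. By (L1), it remains to show that $J=J_k^+\otimes\det$ does not occur in genus $k$.

Suppose that $\lambda:\cF_k\to J$ is a surjection of $(\fg,K)$-modules. The module $J$ contains $\Lambda^kV_+\boxtimes\sgn$, so $\lambda$ is non-zero on that isotypic subspace. By Lemma~\ref{lem:fock}(ii), after composing $\lambda$ with an element of the enveloping algebra of $\fsp_{2k}(\C)$, we have $\lambda(y_i\Delta_I)\ne0$ for some $i$ and $I$. Let $M_\alpha$ be the cofactor of $x_{\alpha i}$ in $\Delta_I$. Expanding along the $i$-th column gives
$$y_i\Delta_I=\sum_{\alpha\in I}\Big(\sum_l x_{\alpha l}y_l\Big)M_\alpha=\sum_{\alpha\in I}X_\alpha M_\alpha.$$
The $M_\alpha$ have $K^0$-type $\Lambda^{k-1}\fp$, which $J_k$ does not contain. Hence $\lambda(M_\alpha)=0$ and $\lambda(y_i\Delta_I)=0$, a contradiction.
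\end{proof}

\subsection{The Kudla-Millson lift}
Let $1\le g\le n-1$, and let $(e_I)$ be the basis of $\Lambda^g\fp^*$ obtained from the dual basis of $(X_\alpha)$. Up to a constant, the Kudla-Millson form is
$$\sum_{|I|=g}\Delta_I\otimes e_I\in(\cF_g\otimes\Lambda^g\fp^*)^{K^0}.$$
Together with the Gaussians at the definite places, it defines a Schwartz function $\varphi$ on $(V\otimes_\Q\R)^g$ with values in closed $g$-forms on $D$. This function is invariant under $G^0$, and under $G(F_{v_0})$ up to sign. It satisfies (see~\cite{KM86})
\begin{equation}\label{eq:wedge}
\varphi(x_1,\dots,x_g)=\varphi(x_1)\wedge\dots\wedge\varphi(x_g).
\end{equation}

For $\phi\in\cS(V(\A_f)^g)$ and $h'\in\Mp_{2g}(\A)$, the form
$$\theta(h',\phi)=\sum_{x\in V^g}\omega(h')(\varphi\otimes\phi)(x)$$
is invariant under some congruence subgroup $\Gamma'\subset\Gamma$. The \emph{lift} of a closed $(n-k)$-codimensional form, that is, of a closed form $\eta$ of degree $k=n-g$ on $Y=\Gamma\backslash D$, is the automorphic form
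$$\theta(\eta,\phi)(h')=\frac1{[\Gamma:\Gamma']}\int_{\Gamma'\backslash D}\theta(h',\phi)\wedge\eta.$$

\begin{thm}[Kudla-Millson~\cite{KM90}]\label{thm:km}
The lift $\theta(\eta,\phi)$ is attached to a holomorphic Hilbert-Siegel cusp form of genus $g$ and weight $m/2$. Each of its Fourier coefficients is a finite linear combination of periods $\int_{Z_W}\eta$ over special cycles of dimension $n-g$.
\end{thm}

For a general signature, the singular Fourier coefficients involve an Euler form. That form is zero in signature $(n,1)$.

\section{\bf Theta lifts of harmonic forms}\label{sec:lifting}

\begin{thm}\label{thm:main}
Let $Y$ be a closed congruence hyperbolic $n$-manifold of simplest type. Let $k$ satisfy~\eqref{eq:range}, and put $g=n-k$. For every non-zero harmonic $k$-form $\eta$ on $Y$, there is a $\phi\in\cS(V(\A_f)^g)$ such that $\theta(\eta,\phi)\ne0$.
\end{thm}

\begin{rem}\rm
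The form $\eta$ need not be a Hecke eigenform, and there is no condition on the level. For $F=\Q$ and $(n,k)=(3,1)$, the lift has genus $2$ and weight $2$, which is the situation of~\cite{HST}. For $k<(n-1)/2$, the representations involved are not tempered.
\end{rem}

\begin{proof}
Call a harmonic form \emph{null} if all its lifts vanish, and suppose that $Y$ carries a non-zero null form. Put $d=n-2k\ge1$. The second inequality in~\eqref{eq:range} says that $n\le 3d+4$, so
\begin{equation}\label{eq:N}
N\le 3d+5.
\end{equation}
We have $m\le2g\le2m-2$, and the point in Theorem~\ref{thm:gqt} is
$$s_1=g-\frac m2+1=\frac{d+1}{2}.$$
We reach a contradiction in five steps.
\begin{enumerate}
\item[(a)] We find a representation $\Pi$ all of whose twists give only null forms.
\item[(b)] We show that at most one pair $(\tau_i,b_i)$ of $\Pi$ can contribute a zero at $s_1$, and that its $\tau_i$ lives on $\GL_2$.
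\item[(c)] We remove this zero by a quadratic twist.
\item[(d)] We remove the local obstructions by a twist by some $\det_T$, so that the global lift is non-zero.
\item[(e)] We show that the Kudla-Millson form detects this lift.
\end{enumerate}

\medskip
(a) Being null is unaffected by passage to a congruence cover, and by pull-back under $G(F)$. Let $\cN\subset\cH^k$ consist of those $\eta$ for which every $\eta_a$ is null. Pull our null form back to some $\Gamma_U\backslash D$, which is a component of
$$G(F)\backslash\big(G(F_{v_0})/K^0\times G(\A_f)/U\big),$$
and extend it by zero to the other components. This shows that $\cN\ne0$.

Clearly $\cN$ is stable under $G(\A_f)$. It is also stable under $K$: if $\kappa\in K$, and $\gamma\in G(F)$ lies in the same component of $G(F_{v_0})$, then $(\kappa\eta)_a=\gamma^*\eta_{\gamma a}$. By~\eqref{eq:matsushima}, there is therefore an irreducible $\Pi\subset\cA$, with $\Pi_{v_0}$ an extension of $J_k$, such that
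\begin{equation}\label{eq:null}
\Hom_{K^0}(\Lambda^k\fp,\Pi)\subset\cN.
\end{equation}
If $T$ contains no definite place, multiplication by $(\chi\circ\nu)\det_T$ preserves $\cA$ and multiplies each $\eta_a$ by a sign. So~\eqref{eq:null} also holds for all these twists of $\Pi$.

\medskip
(b) Call a pair $(\tau,b)=(\tau_i,b_i)$ from Theorem~\ref{thm:arthur} \emph{long} if $b>d$, and call $a=a_i$ its degree. At $s=s_1$, a pair that is not long contributes to~\eqref{eq:factor} only values at points $\ge1$.

\smallskip
\noindent{\bf Claim:} There is at most one long pair $(\tau,b)$. If there is one, then it has degree $2$, and $F\neq\Q$.

\smallskip
If $a$ is odd, the infinitesimal character of the self-dual representation $\tau_{v_0}$ contains $0$. Then $[b]\subset\rho$, so $b\equiv n\equiv d\pmod 2$. A long pair of odd degree therefore has $b\ge d+2$, and~\eqref{eq:N} forces $a=1$.

Suppose that the degrees of the long pairs of even degree add up to $4$ or more. Then $4(d+1)\le N\le 3d+5$. Hence $d=1$, $m=N=8$, and every $b_i$ equals $2$, contrary to Remark~\ref{rem:det}. So there is at most one long pair of even degree, and its degree is $2$.

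Suppose now that there is a long pair $(\tau,b)$ of degree $1$, and choose it with $b$ maximal. A pair $(\tau',b')$ of degree $2$ with $b'>b$ would give $N\ge b+2b'\ge3d+8$. So $b$ is the largest of all the $b_i$. The character $\tau$ is quadratic or trivial. By~\eqref{eq:factor}, the function $L^S(s,\Pi\otimes\tau\circ\nu)$ is holomorphic for $\re s>(b+1)/2$ and has a pole at
$$\frac{b+1}2=\frac m2-j,\qquad\text{where}\quad 0\le j=\frac{n-b}2\le k-1.$$
By Theorem~\ref{thm:pole}, some extension of $J_k$ occurs in genus $j<k$. This contradicts Lemma~\ref{lem:arch}.

Finally, if $n=3$, a long pair of degree $2$ would be the only pair and would have $b=2$, again contrary to Remark~\ref{rem:det}. So $n\ge4$ and $F\ne\Q$. This proves the claim.

\smallskip
We record two properties of the long pair $(\tau,b)$, if it exists. Let $v$ be real, and let $\{w_v,-w_v\}$ be the infinitesimal character of $\tau_v$. The two strings $\pm w_v+[b]$ together form a sub-multiset of $\rho$. So $2w_v\in\Z$, and we may take $w_v\ge0$. The only entry that can be repeated in $\rho$ is $0$, so the strings share at most one point. Hence
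\begin{equation}\label{eq:w}
w_v\ge\frac{b-1}2\ge\frac12.
\end{equation}
As $\tau_v$ is unitary and generic, it is a discrete series representation, with $L$-factor $\Gamma_\C(s+w_v)$.

Secondly, if $b\not\equiv d\pmod2$, then $\tau$ has trivial central character. Indeed, $2w_v\equiv n-b$ is then odd, so the central character is trivial at $v$. If it were globally non-trivial, the self-dual representation $\tau$ would be induced from the corresponding quadratic field. That field would be split at $v$, and $\tau_v$ would not be in the discrete series.

\medskip
(c) Choose a finite place $v_1\nmid2$ at which $V$ is split and unramified, and at which $\Pi$ and the $\tau_i$ are unramified. Let $S_0$ be a finite set that contains $v_1$, the places above $2$ and $\infty$, all places of ramification, and all places where the Satake parameters in Theorem~\ref{thm:arthur} fail to agree. We look for a quadratic character $\chi$ such that
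\begin{enumerate}
\item[(i)] $\Pi_{v_0}\otimes\chi_{v_0}\circ\nu$ is $J_k^+$ or $J_k^+\otimes\det$;
\item[(ii)] $\chi_{v_1}$ is ramified;
\item[(iii)] $L^S(s,\Pi\otimes\chi\circ\nu)$ is finite and non-zero at $s_1$, where $S$ is the union of $S_0$ and the places where $\chi$ ramifies.
\end{enumerate}
By weak approximation, the components of $\chi$ at $S_0$ can be prescribed freely, so (i) and (ii) can be met. By (ii), no $\tau_i\otimes\chi$ is trivial. So the pairs that are not long contribute finite non-zero factors to~\eqref{eq:factor}. If there is no long pair, (iii) follows.

Otherwise, let $(\tau,b)$ be the long pair. We need
$$L^S(t,\tau\otimes\chi)=L(t,\tau\otimes\chi)\prod_{v\in S}L(t,\tau_v\otimes\chi_v)^{-1}\ne0$$
for all $t\in s_1+[b]$, where $L(s,\tau\otimes\chi)$ is the complete $L$-function.

We first make the local factors finite at these points. For $v=v_1$ and for $v\in S\setminus S_0$, they equal $1$. For $v$ real, they are finite because $t+w_v\ge s_1>0$ by~\eqref{eq:w}. Let $v\ne v_1$ be a finite place in $S_0$. The factor $L(s,\tau_v\otimes\chi_v)$ can have a real pole only if $\tau_v$ is a subquotient of a principal series with characters $\mu_1,\mu_2$, and some $\mu_i\chi_v$ is a real power of $|\cdot|_v$. This excludes at most two characters $\chi_v$. Since $F_v^\times$ has at least four characters of order dividing $2$, we can prescribe one that is not excluded.

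The complete $L$-function does not vanish at $t\ge1$, nor at $t\le0$ by the functional equation. This leaves $t=1/2$, which occurs only if $b\not\equiv d\pmod 2$. In that case $\tau$ has trivial central character, so $\varepsilon(1/2,\tau_v\otimes\chi_v)=\chi_v(-1)$ for $v\notin S_0$, and
$$\varepsilon(1/2,\tau\otimes\chi)=\prod_{v\in S_0}\varepsilon(1/2,\tau_v\otimes\chi_v)\,\chi_v(-1).$$
Since $F\ne\Q$, there is a definite place $v$, and we have not yet prescribed $\chi_v$. We have $\tau_v\otimes\sgn\simeq\tau_v$, so the two choices of $\chi_v$ give opposite root numbers. Prescribe the components at the definite places so that the root number is $+1$. By Waldspurger~\cite{Wal}, or Friedberg and Hoffstein~\cite[Theorem~B]{FH}, there is then a quadratic $\chi$ with the prescribed components at $S_0$ and with $L(1/2,\tau\otimes\chi)\ne0$. This gives (iii).

\medskip
(d) Put $\Pi'=\Pi\otimes\chi\circ\nu$. At $v_1$, both $\Pi'_{v_1}$ and $\Pi'_{v_1}\otimes\det$ are subquotients of principal series whose characters are all ramified. The Witt index of $V_{v_1}$ is at least $k+1$, so by (L3) neither occurs in genus $k$. By (L1), both occur in genus $m-(k+1)=g$.

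Let $T$ consist of
\begin{itemize}
\item the finite places $v\in S\setminus\{v_1\}$ at which $\Pi'_v$ does not occur in genus $g$;
\item the place $v_0$, if $\Pi'_{v_0}=J_k^+\otimes\det$;
\item the place $v_1$, if this is needed to make $|T|$ even.
\end{itemize}
Set $\Pi''=\Pi'\otimes\det_T$. Every component of $\Pi''$ occurs in genus $g$. At $v_1$ we have just seen this. At the other finite places of $S$ it follows from (L1), as $2g\ge m$. Outside $S$ it follows from (L2), and at the definite places $\Pi''_v$ is trivial. At $v_0$ we have $\Pi''_{v_0}=J_k^+$, and Lemma~\ref{lem:arch} applies. That lemma also shows that $\Theta_j(\Pi'')=0$ for $j<g$.

Since $T\subset S$, we have $L^S(s,\Pi'')=L^S(s,\Pi')$. So Theorem~\ref{thm:gqt} and step (c) give $\Theta_g(\Pi'')\ne0$.

\medskip
(e) The pairing $B$ of~\eqref{eq:B} is thus non-zero on $\Pi''$. By density, it is non-zero on some $\Phi$ whose real components lie in the Fock models.

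For $X\in\fg$ we have $B(X\Phi,f)=-B(\Phi,Xf)$, and $J_k^+$ is generated by its $K$-type $\sigma$. So $B(\Phi,f)\ne0$ for some $\Phi$ and some pure tensor $f$ of type $\sigma$. As $\sigma$ is self-dual, we may take $\Phi$ to be of type $\sigma$ at $v_0$ and invariant at the definite places. The symplectic Lie algebras act on $B(\Phi,f)$ by differentiation in $h'$. Hence Lemma~\ref{lem:fock} provides $I$, $\phi$ and $h'$ such that
$$B(\Delta_I\otimes\phi,f)(h')\ne0.$$
Here we omit the Gaussians at the definite places from the notation.

Let $\eta=\sum_{|J|=k}f_J\otimes e_J$ be a non-zero element of $\Hom_{K^0}(\Lambda^k\fp,\Pi'')$ whose image is the $K$-span of $f$. The $\Delta_I$ and the $f_J$ span two copies of the same irreducible representation of $K^0$. By Schur's lemma, the invariant pairing $(\Delta,f')\mapsto B(\Delta\otimes\phi,f')(h')$ between them is a non-zero multiple of the exterior product $\Lambda^g\times\Lambda^k\to\Lambda^n$. It follows that
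$$\sum_{I,J}B(\Delta_I\otimes\phi,f_J)(h')\ e_I\wedge e_J\ne0.$$
Splitting the integral~\eqref{eq:B} over connected components expresses this sum as a linear combination of finitely many values $\theta(\eta_a,\omega(a)\phi)(h')$, with $a\in G(\A_f)$. So some $\eta_a$ is not null. This contradicts~\eqref{eq:null} for the twist $\Pi''$.
\end{proof}

\begin{rem}\rm
The bound $3k\le n+2$ enters only in step (b). Without it, one has to allow long pairs of degree $4$, and all quadratic twists of such a representation can have root number $-1$. For this reason we do not expect Theorem~\ref{thm:main} to hold for every $k<n/2$ when $n$ is large. We have not proved that it fails.
\end{rem}

\section{\bf Application to geodesic cycles}\label{sec:cycles}

We now return to Question~\ref{q:main}.

\begin{thm}\label{thm:span}
Let $Y$ be a closed congruence hyperbolic $n$-manifold of simplest type, and let $1\le k<n/2$ with $3k\le n+2$.
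\begin{enumerate}
\item[(a)] The space $H_k(Y,\Q)$ is spanned by special cycles. In particular, it is spanned by closed immersed totally geodesic submanifolds.
\item[(b)] The space $H^{n-k}(Y,\Q)$ is spanned by transfers, from congruence covers of $Y$, of cup products of $n-k$ classes dual to totally geodesic hypersurfaces.
\end{enumerate}
\end{thm}

The pair $(n,k)=(4,2)$ satisfies $3k\le n+2$. The next result shows that the hypothesis $k<n/2$ cannot be dropped.

\begin{thm}\label{thm:four}
Over every real quadratic field $F$, there is a closed congruence hyperbolic $4$-manifold $Y$ of simplest type such that $H_2(Y,\Q)$ is not spanned by closed immersed totally geodesic surfaces.
\end{thm}

\begin{cor}
Let $n\ge4$. Totally geodesic surfaces span $H_2(Y,\Q)$ for all closed congruence hyperbolic $n$-manifolds $Y$ of simplest type if and only if $n\ge5$.
\end{cor}

Theorem~\ref{thm:span} follows quickly from Theorem~\ref{thm:main}, so we give that deduction now. Theorem~\ref{thm:four} is proved in the two subsections after it.

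\begin{proof}[Proof of Theorem~\ref{thm:span}]
(a) If the special cycles do not span, some non-zero harmonic $k$-form $\eta$ has period $0$ over each of them. By Theorem~\ref{thm:km}, all lifts of $\eta$ vanish. This contradicts Theorem~\ref{thm:main}.

(b) Let $\eta$ be a harmonic $k$-form that pairs to zero with all these transfers, and put $g=n-k$. If $\phi=\phi_1\otimes\dots\otimes\phi_g$, then~\eqref{eq:wedge} gives
$$\theta(1,\phi)=\theta(1,\phi_1)\wedge\dots\wedge\theta(1,\phi_g)$$
on a congruence cover of $Y$. By Theorem~\ref{thm:km} in genus $1$ and Poincar\'e duality, the class of each factor is a linear combination of classes dual to special hypersurfaces. So $\theta(\eta,\phi)(1)=0$, first for such $\phi$ and then for all $\phi$ by linearity.

Hence every lift of $\eta$ vanishes on $\Mp_{2g}(\A_f)$, and so on the dense subset $\Sp_{2g}(F)\Mp_{2g}(\A_f)$ of $\Mp_{2g}(\A)$. Theorem~\ref{thm:main} now gives $\eta=0$, and (b) follows by Poincar\'e duality.
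\end{proof}

\subsection{\bf The four-manifold}
Let $F$ be real quadratic. Take the quaternion algebra over $F$ that is ramified exactly at the two real places. Let $V$ be the orthogonal sum of its norm form and a line that is negative at $v_0$ and positive at the other real place. Then $n=4$, and $V_v$ is split at every finite place.

We have $G(F_v)=\SO(V_v)\times\{\pm1\}$. By (L1), exactly one of the two extensions of an irreducible representation $\pi_v$ of $\SO(V_v)$ occurs in genus $2$. Let $e(\pi_v)$ be the sign by which $-1$ acts in that extension. For $v$ finite, Gan and Savin~\cite[Theorem~1.4]{GS} show that
$$e(\pi_v)=\varepsilon(1/2,\pi_v).$$
(For the Howe duality needed in residue characteristic $2$, see~\cite{GT}.)

Let $\pi_v$ be a subquotient of the principal series with characters $\mu_1,\mu_2$. Assume either that $\pi_v$ is a quadratic twist of a spherical representation, or that $\mu_1^2$ and $\mu_2^2$ are ramified. In both cases, the multiplicativity of local factors~\cite{LR} gives
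\begin{equation}\label{eq:sign}
e(\pi_v)=\prod_{i=1}^2\varepsilon(1/2,\mu_i)\,\varepsilon(1/2,\mu_i^{-1})=\mu_1\mu_2(-1).
\end{equation}
A twist by $\chi_v\circ\nu$ multiplies both $\mu_i$ by $\chi_v$, so it does not change this sign.

The irreducible unitary representations of $G^0$ with cohomology in degree $2$ are two discrete series, which $\SO(V_{v_0})$ interchanges~\cite[VI.4]{BW}. They induce a single irreducible representation $\delta$ of $\SO(V_{v_0})$, and $\delta\otimes\sgn\circ\,\nu\simeq\delta$. Put $e_\infty=e(\delta)e(\mathbf 1)$, where $\mathbf 1$ is the trivial representation at the definite place.

\begin{lem}\label{lem:exist}
There is an irreducible automorphic representation $\pi$ of $\SO(V)(\A)$, with real components $\delta$ and $\mathbf 1$, such that
\begin{equation}\label{eq:minus}
\prod_v e(\pi_v\otimes\chi_v\circ\nu)=-1
\end{equation}
for every family $(\chi_v)$ of local characters of order dividing $2$.
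\end{lem}

\begin{proof}
Let $U_0\subset\SO(V)(\A_f)$ be a compact open subgroup that is hyperspecial at every place, and put $\Gamma_0=G(F)\cap G^0\cap U_0$. Let $u$ be a finite place of large norm $q$. Choose characters $\mu_1,\mu_2$ of $\F_q^\times$ with $\mu_i^2\ne1$ and $\mu_1\mu_2(-1)=-e_\infty$. Let $E$ be the corresponding principal series representation of $\SO_5(\F_q)$, viewed as a representation of $U_0$.

Fix a $\Gamma_0$-invariant triangulation of $D$ in which the stabiliser $\Gamma_c$ of each simplex $c$ fixes $c$ pointwise. Summing over the finitely many orbits of simplices, we have
$$\sum_j(-1)^j\dim H^j(\Gamma_0,E)=\sum_c(-1)^{\dim c}\dim E^{\Gamma_c}.$$
A non-trivial element of $\Gamma_c$ fixes a proper subvariety of the flag variety, so its trace on $E$ is $O(q^{-1}\dim E)$, uniformly in the $\mu_i$. As $q\to\infty$, the right hand side divided by $\dim E$ therefore tends to the orbifold Euler characteristic of $\Gamma_0\backslash D$. This is positive, by the Gauss-Bonnet theorem. By strong approximation, $\Gamma_0$ acts transitively on the flags over $\F_q$, so $H^0$ and $H^4$ have dimension at most $1$. Hence $H^2(\Gamma_0,E)\ne0$ for large $q$.

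Matsushima's formula now gives an automorphic $\pi$ with real components $\delta$ and $\mathbf 1$, and with $(\pi_f\otimes E)^{U_0}\ne0$. So $\pi_v$ is spherical for all finite $v\ne u$, and $\pi_u$ contains the character $(\mu_1,\mu_2)^{-1}$ of an Iwahori subgroup. By~\cite{Roc}, $\pi_u$ is a subquotient of a principal series whose characters restrict to $\mu_1^{\pm1}$ and $\mu_2^{\pm1}$ on the units. By~\eqref{eq:sign}, the product in~\eqref{eq:minus} equals $e_\infty\cdot\mu_1\mu_2(-1)=-1$.
\end{proof}

Extend $\pi$ to an automorphic representation $\Pi$ of $G(\A)$ in which every local $-1$ acts trivially. A non-zero element of $\Hom_{K^0}(\Lambda^2\fp,\Pi)$, translated by a suitable element of $G(\A_f)$, restricts to a non-zero harmonic $2$-form $\eta$ on $Y=\Gamma_U\backslash D$. We take $U$ small enough for $\Gamma_U$ to be torsion-free.

\subsection{\bf Vanishing of the periods}

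\begin{proof}[Proof of Theorem~\ref{thm:four}]
It suffices to show that $\eta$ has period $0$ over every closed oriented totally geodesic surface immersed in $Y$.

Such a surface comes from a real subspace $W_\R\subset V_{v_0}$ of signature $(2,1)$ whose stabiliser in $\Gamma_U$ acts cocompactly on the corresponding plane. The identity component of the Zariski closure of this stabiliser is an $F$-group. Over $\R$ it lies in $\SO(W_\R)\times\SO(2)$, and it surjects onto the first factor by Borel density. So its derived group is $\SO(W_\R)$. The fixed space $W_\R^\perp$ of the derived group is then defined over $F$. It is therefore enough to treat the special cycles $Z_W$.

Suppose that $\int_{Z_W}\eta\ne0$, and put $H=\Or(W)\subset G$. Write $[H]=H(F)\backslash H(\A)$, and similarly for other groups. By strong approximation for $\Spin(W)$, the period is a non-zero multiple of $P(1)$, where
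$$P(h)=\int_{[\Spin(W)]}f(h_1h)\,dh_1,\qquad h\in H(\A),$$
for a suitable $f\in\Pi$. The function $P$ is invariant under $H(F)$ and under the image of $\Spin(W)(\A)$, so it factors through a compact abelian quotient of $H(\A)$. One of its Fourier coefficients is non-zero. This gives an automorphic character $\xi$ of $H(\A)$, trivial on the image of $\Spin(W)(\A)$, for which the functional
$$\ell(f')=\int_{[H]}f'(h)\xi(h)\,dh$$
is non-zero on $\Pi$.

Each $\xi_v$ factors through $(\det,\nu)$. So it extends to a character $\tilde\xi_v=\det^{a_v}\cdot(\chi_v\circ\nu)$ of $G(F_v)$. Then $\ell$ gives a non-zero $H(F_v)$-invariant functional on $\Pi_v\otimes\tilde\xi_v$. Its matrix coefficients are bounded, because $[G]$ is compact. By Witt's theorem, $G(F_v)/H(F_v)$ is the closed orbit in $V_v^2$ of a basis of $W^\perp$. Integrating Schwartz functions against the matrix coefficients over this orbit shows that $\Pi_v\otimes\tilde\xi_v$ occurs in genus $2$. By the definition of $e$,
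$$\tilde\xi_v(-1)=e(\pi_v\otimes\chi_v\circ\nu)\qquad\text{for all }v.$$

Write $-1_V=(-1_W)(-1_{W^\perp})$. The second factor has determinant $1$ and totally positive spinor norm. The spinor norms of $\SO(W)(F)$ are the reduced norms of a quaternion algebra, so they include all totally positive elements. Hence some $h_0\in H(F)$ has the same determinant and spinor norm as $-1_V$, and
$$\prod_v e(\pi_v\otimes\chi_v\circ\nu)=\prod_v\tilde\xi_v(-1)=\xi(h_0)=1.$$
This contradicts~\eqref{eq:minus}.
\end{proof}

\end{document}
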